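\documentclass[10pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{a4wide}
\usepackage{amsmath,amsthm,amssymb,esint}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\II}{II}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\sgn}{sgn}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ha}{\mathcal{H}}
\newcommand{\Le}{\mathcal{L}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\dd}{\,\mathrm{d}}
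\newcommand{\Iso}{GSBV^{2,2}_{\rm iso}(\omega)}

\begin{document}
\begin{center}
\begin{Large}
A Blake-Zisserman-Kirchhoff theory \\
for plates with arbitrary cracks and voids
\end{Large}
\\[0.5cm]
Claude. Autonomous unpublished manuscript
\\[1cm]
\end{center}

\begin{abstract}
We study thin nonlinearly elastic plates in the bending regime which may contain voids and brittle cracks. We prove compactness and $\Gamma$-convergence to the Blake-Zisserman-Kirchhoff functional of Santilli and Schmidt without any condition on the geometry of these defects and without any regularizing term. In particular, their minimal droplet assumption can be dropped, and the theory is also obtained from the three-dimensional nonlinear Griffith energy. We need neither an $L^\infty$ bound on the deformations nor an upper bound on the stored energy. The main tool is a geometric rigidity estimate for functions with jumps, in every dimension, which holds outside a set whose perimeter is controlled by the area of the jump set.
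\end{abstract}

\tableofcontents

\section{Introduction}

We investigate thin elastic bodies that can release energy by forming voids or by breaking. If $\Omega\subset\R^3$ is the reference configuration, $v$ the deformation and $A\subset\Omega$ the void, the energy of such a body has the form
\begin{align}\label{eq:bulk}
 (v,A)\mapsto \int_{\Omega\setminus A}W(\nabla v)\dd x+\int_{J_v\cap A^0}\phi(\nu(v))\dd\Ha^2+\int_{\Omega\cap\partial^*A}\psi(\nu(A))\dd\Ha^2 .
\end{align}
The stored energy $W$ is minimized on $\SO(3)$. The norms $\phi$ and $\psi$ give the cost per unit area of the cracks $J_v$ and of the boundary of the void; see Section~\ref{sec:notation} for the notation. For Sobolev maps $v$ this is the model for soft inclusions of \cite{BCS}, and for $A=\emptyset$ it is the nonlinear Griffith energy of variational fracture mechanics \cite{FM,DFT}.

We are concerned with plates $\Omega_h=\omega\times(0,h)$ as $h\to0$. Bending such a plate costs energy of order $h^3$, and a cut through it has area of order $h$. The two effects therefore compete if the surface terms are weighted by $h^2$. After division by $h^3$ the expected limit is
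\begin{align}\label{eq:limit-intro}
 (r,D)\mapsto\frac1{24}\int_{\omega\setminus D}Q_2(\II)\dd x'+\int_{J_{(r,\nabla r)}\cap D^0}\phi_0(\nu)\dd\Ha^1+\int_{\omega\cap\partial^*D}\psi_0(\nu)\dd\Ha^1 .
\end{align}
Here $D\subset\omega$ is the limiting void, and $r$ is an isometric immersion with second fundamental form $\II$ which may be torn along $J_r$ and folded along $J_{\nabla r}$. Thus Kirchhoff's energy is coupled to surface terms of the type introduced by Blake and Zisserman \cite{BZ}.

For purely elastic plates, Kirchhoff's theory was derived by Friesecke, James and M\"uller \cite{FJM} from their geometric rigidity estimate. Cracks and voids have been treated for membranes \cite{BF,SS21}, and cracks also in linearly elastic plates \cite{AT}; see \cite{Har} for recent Korn inequalities on thin cracked domains. In the nonlinear bending regime, Schmidt \cite{Sch} derived a theory for brittle beams from a planar Griffith energy. He used the piecewise rigidity estimate of \cite{FS}, which is restricted to two dimensions.

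The functional \eqref{eq:limit-intro}, with $\phi_0=2\psi_0$, was found by Santilli and Schmidt \cite{SS} as a limit of the model with soft inclusions. Their compactness theorem and lower bound require a `minimal droplet assumption'. This is a bound on the volume of tubular neighborhoods of the voids, which essentially excludes structures much finer than $h$. They ask whether it can be dropped, and they point to the lack of a three-dimensional rigidity estimate as the obstacle. The strongest subsequent result known to us is due to Friedrich, Kreutz and Zemas \cite{FKZplates}, building on \cite{FKZrig,FKZrods}. They construct recovery sequences for all admissible limiting configurations. They also replace the droplet assumption by a curvature penalization: the voids are of class $C^2$, and $h^2\kappa_h\int_{\partial A\cap\Omega_h}|\II_{\partial A}|^2\dd\Ha^2$ is added to the energy, where $h^{52/25}\ll\kappa_h\ll h^2$. Both papers assume that the deformations are uniformly bounded and have no cracks outside the voids. Both also assume that $W$ grows at most quadratically, which excludes $W(X)\to\infty$ as $\det X\to0$.

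In Theorems~\ref{theo:main} and~\ref{theo:compactness} we remove all of these hypotheses. We show that \eqref{eq:limit-intro} is the $\Gamma$-limit of the unmodified energies \eqref{eq:bulk} for all norms $\phi\le2\psi$. This answers the question of \cite{SS}, and it also gives a bending theory for brittle plates starting from the nonlinear Griffith energy.

The key is Theorem~\ref{theo:rigidity}. It states that, in every dimension $n$, a deformation $y$ with jumps admits a rotation $R$ and a set $E$ such that
\[
 \|\nabla y-R\|_{L^p(U\setminus E)}\le C\|\dist(\nabla y,\SO(n))\|_{L^p(U)},\qquad \Ha^{n-1}(\partial^*E)\le C\Ha^{n-1}(J_y).
\]
The linear counterpart is the Korn inequality of Cagnetti, Chambolle and Scardia \cite{CCS}, which was preceded by \cite{CCF} and, in the plane, by \cite{CFI}. The earlier nonlinear estimates for $n\ge3$ in \cite{Fr20,FKZrig} involve second gradients or the curvature of the voids.

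We finish with an outline of the proofs. Along a segment that misses the crack, a map with small strain can hardly increase distances. In contrast to the linear theory, this gives no lower bound, since the segment may bend. We obtain the lower bound by applying the same argument to a generalized inverse of a Lipschitz approximation of $y$. Both arguments apply to most segments, because the region spoiled by the crack and its image have small projections. The use of a map together with its inverse goes back to John \cite{John}, and related estimates for pairs of points appear in the multiwell rigidity theorems of \cite{CS,JL}. Selecting segments that miss the crack is the basic idea of \cite{CCF}. The result is an estimate in measure, which a Whitney type construction turns into the full estimate.

For the bulk energy of the plate we then follow the scheme of \cite{SS,FKZplates}, with good cubes of size $h$ and an $SBV$ closure argument. For the surface energy we reduce the problem to thin rods, as is done in \cite{FKZplates}. Without any regularity of the voids, we have to show that a rod cannot fold as long as a positive fraction of its fibers is intact. For this we combine Theorem~\ref{theo:rigidity} with the Liouville theorem of \cite{CGP}. The recovery sequences use the sheared ansatz of \cite{SS} and a version for cracked domains of the truncation argument of \cite{FJM}.

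\section{Notation and preliminaries}\label{sec:notation}

We write $x=(x',x_3)$ for points of $\R^3$. For $X\in\R^{3\times3}$, the matrix $X'$ consists of the first two columns and $X''$ is the upper left $2\times2$ block. Throughout, $n\ge2$ and $1<p<\infty$. A \emph{rigid motion} is a map $x\mapsto Rx+b$ with $R\in\SO(n)$. For a map $y$ from a subset of $\R^n$ to $\R^n$ we set
\[
 d_y=\dist(\nabla y,\SO(n)).
\]
The Lebesgue measure of $E$ is $|E|$. The sets of points of density $0$ and $1$ are $E^0$ and $E^1$, and $\partial^*E$ is the complement of their union. The class of subsets of $U$ with finite perimeter in $U$ is $\F(U)$. Unit normals are denoted by $\nu$. Inclusions between $(n-1)$-dimensional sets are understood up to $\Ha^{n-1}$-null sets. Finally, $\M f$ is the Hardy--Littlewood maximal function of $f$, extended by zero to $\R^n$.

Let $U\subset\R^n$ be bounded and open. The space $GSBV^p(U,\R^m)$ consists of the maps $u$ with $\nabla u\in L^p$ and $\Ha^{n-1}(J_u)<\infty$ all of whose truncated components lie in $SBV(U)$, and $SBV^p=GSBV^p\cap SBV$. It is a vector space. It is stable under composition with Lipschitz maps and under multiplication by $\chi_E$, $E\in\F(U)$. We refer to \cite{AFP} and \cite[Section~2]{DFT} and use the following known results.

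\begin{itemize}
\item \emph{Coarea formula} \cite[Theorems~3.40, 4.34]{AFP}. For scalar $u\in GSBV^p(U)$, almost all sets $\{u>t\}$ lie in $\F(U)$, and
\begin{align}\label{eq:coarea}
 \int_{t_0}^{t_1}\Ha^{n-1}\big(U\cap\partial^*\{u>t\}\setminus J_u\big)\dd t=\int_{\{t_0<u<t_1\}}|\nabla u|\dd x .
\end{align}
\item \emph{Slicing} \cite[Section~3.11]{AFP}. Let $u\in GSBV^p(U,\R^m)$ and $|\xi|=1$. Almost every line parallel to $\xi$ meets $J_u$ in finitely many points. Away from these points the approximate limit of $u$ exists on the line and is locally of class $W^{1,p}$, with derivative $\nabla u\,\xi\in L^p$. At these points its one-sided limits are the two traces of $u$. Moreover, $\int_S|\nu\cdot\xi|\dd\Ha^{n-1}=\int_{\xi^\perp}\#(S\cap(z+\R\xi))\dd z$ for rectifiable $S$.
\item \emph{Ambrosio's theorem} \cite[Theorems~4.7, 4.8, 4.36]{AFP}. Suppose $\|\nabla u_k\|_{L^p}+\Ha^{n-1}(J_{u_k})\le C$ and $(u_k)\subset GSBV^p$ is \emph{bounded in measure}, i.e., $\lim_{T\to\infty}\limsup_k|\{|u_k|>T\}|=0$. Then a subsequence converges a.e.\ to some $u\in GSBV^p$, and $\nabla u_k\rightharpoonup\nabla u$ in $L^p$.
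\item \emph{Geometric rigidity} (\cite[Theorem~3.1]{FJM}, and \cite[Section~2.4]{CS} for $p\neq2$). If $U$ is a Lipschitz domain, then for each $v\in W^{1,p}(U,\R^n)$ there is a rigid motion $a$ with
\begin{align}\label{eq:FJM}
 \|v-a\|_{W^{1,p}(U)}\le C(U,p)\|d_v\|_{L^p(U)} .
\end{align}
\item \emph{Piecewise rigidity} \cite[Theorems~1.1, 3.1]{CGP}. If $u\in SBV^p(U,\R^n)$ and $\nabla u\in\SO(n)$ a.e., then $u$ is a rigid motion on each set of a Caccioppoli partition of $U$. If $u\in SBV^p(U)$ has bounded gradient, then $\operatorname{curl}\nabla u$ is a measure concentrated on $J_u$.
\end{itemize}

If $f$ is affine and $B$ is a ball of radius $\rho$, then $|f|\ge t\sup_B|f|$ on $B$ outside a set of measure $Ct\rho^n$. Consequently,
\begin{align}\label{eq:affine}
 \sup_B|f|+\rho|\nabla f|\le C(\kappa)\fint_X|f|\dd x\qquad\text{if }X\subset B,\ |X|\ge\kappa\rho^n .
\end{align}

We call $K\subset\R^n$ \emph{$\delta$-small} if it is an at most countable union of open balls whose radii satisfy $\sum_i\rho_i^{n-1}\le\delta$. In this case $|K|\le C\delta^{n/(n-1)}$, and both $\partial^*K$ and the projection of $K$ onto any hyperplane have $\Ha^{n-1}$-measure at most $C\delta$. The image of $K$ under an $L$-Lipschitz map of $\R^n$ lies in an $L^{n-1}\delta$-small set. For a Borel set $J$ with $\Ha^{n-1}(J)<\infty$ and $\eta>0$ we define
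\[
 Z(J,\eta)=\big\{x\in\R^n:\Ha^{n-1}(J\cap B_\rho(x))>\eta\rho^{n-1}\text{ for some }\rho>0\big\}.
\]
By Vitali's covering lemma,
\begin{align}\label{eq:vitali}
 Z(J,\eta)\text{ is contained in a }5^{n-1}\eta^{-1}\Ha^{n-1}(J)\text{-small set.}
\end{align}

\section{Models and main results}\label{sec:results}

Let $\omega\subset\R^2$ be a bounded Lipschitz domain, $\Omega_h=\omega\times(0,h)$ and $\Omega=\Omega_1$. The stored energy is a Borel function $W:\R^{3\times3}\to[0,+\infty]$ such that
\begin{itemize}
\item $W(RX)=W(X)$ for all $X\in\R^{3\times3}$ and $R\in\SO(3)$,
\item $W$ is finite and of class $C^2$ near $\SO(3)$,
\item $W(\Id)=0$ and $W(X)\ge c\dist^2(X,\SO(3))$ for some $c>0$.
\end{itemize}
We fix two norms $\phi,\psi$ on $\R^3$ with $\phi\le2\psi$. This inequality says that a crack is not more expensive than the two faces of a thin void. For $v\in GSBV^2(\Omega_h,\R^3)$ and $A\in\F(\Omega_h)$ let
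\[
 \mathcal J_h(v,A)=\int_{\Omega_h\setminus A}W(\nabla v)\dd x+h^2\int_{J_v\cap A^0}\phi(\nu)\dd\Ha^2+h^2\int_{\Omega_h\cap\partial^*A}\psi(\nu)\dd\Ha^2 .
\]
We rescale by $y(x)=v(x',hx_3)$ and $D=\operatorname{diag}(1,1,h^{-1})A$, and we write $\nabla_hy=(\nabla'y,h^{-1}\partial_3y)$ and $\nu_h=(\nu',h^{-1}\nu_3)$. Then $h^{-3}\mathcal J_h(v,A)$ equals
\[
 \E_h(y,D)=h^{-2}\int_{\Omega\setminus D}W(\nabla_hy)\dd x+\int_{J_y\cap D^0}\phi(\nu_h)\dd\Ha^2+\int_{\Omega\cap\partial^*D}\psi(\nu_h)\dd\Ha^2 .
\]

The values of $y$ in the void do not enter the energy. We therefore let $\mathcal X$ be the space of pairs of a measurable map $y:\Omega\to\R^3$ and a measurable set $D\subset\Omega$, where maps that agree outside $D$ are identified. We say that $(y_h,D_h)\to(y,D)$ in $\mathcal X$ if
\[
 \chi_{D_h}\to\chi_D\quad\text{and}\quad\chi_{\Omega\setminus D_h}y_h\to\chi_{\Omega\setminus D}y\qquad\text{in measure.}
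\]
We set $\E_h=+\infty$ on pairs with no representative in $GSBV^2(\Omega,\R^3)\times\F(\Omega)$. Functions on $\omega$ and subsets of $\omega$ are identified with their $x_3$-independent extensions to $\Omega$.

The limiting deformations belong to
\[
 \Iso=\big\{r\in GSBV^2(\omega,\R^3):\nabla r\in SBV^2(\omega,\R^{3\times2}),\ (\nabla r)^T\nabla r=\Id\text{ a.e.}\big\}.
\]
The bounded elements of this space form the space $SBV^{2,2}_{\rm iso}(\omega)$ of \cite{SS}. For $r\in\Iso$ we write
\[
 R=(\nabla r,\partial_1r\wedge\partial_2r),\qquad\II=(\nabla r)^T\nabla(Re_3),\qquad J_{(r,\nabla r)}=J_r\cup J_{\nabla r}=J_{(r,R)} .
\]
The form $Q_3(X)=D^2W(\Id)[X,X]$ depends only on the symmetric part of $X$ and is positive definite on symmetric matrices. The reduced densities are
\[
 Q_2(Y)=\min\{Q_3(X):X''=Y\},\qquad\phi_0(\nu')=\min_{c\in\R}\phi(\nu',c),\qquad\psi_0(\nu')=\min_{c\in\R}\psi(\nu',c).
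\]
The first minimum is unchanged if $X_{31}$ and $X_{32}$ are prescribed. For $(r,D)\in\Iso\times\F(\omega)$ we define
\[
 \E(r,D)=\frac1{24}\int_{\omega\setminus D}Q_2(\II)\dd x'+\int_{J_{(r,\nabla r)}\cap D^0}\phi_0(\nu)\dd\Ha^1+\int_{\omega\cap\partial^*D}\psi_0(\nu)\dd\Ha^1 ,
\]
and we set $\E=+\infty$ on the rest of $\mathcal X$.

\begin{theorem}\label{theo:main}
\begin{itemize}
\item[(i)] If $(y_h,D_h)\to(r,D)$ in $\mathcal X$, then
\[
 \liminf_{h\to0}\E_h(y_h,D_h)\ge\E(r,D).
\]
\item[(ii)] For every $(r,D)\in\Iso\times\F(\omega)$ there are $(y_h,D_h)$ with $y_h\to r$ and $\chi_{D_h}\to\chi_D$ in measure on $\Omega$ such that
\[
 \lim_{h\to0}\E_h(y_h,D_h)=\E(r,D),\qquad\lim_{h\to0}\|\dist(\nabla_hy_h,\SO(3))\|_{L^\infty(\Omega\setminus D_h)}=0 .
\]
Moreover, either of the following can be achieved.
\begin{itemize}
\item[(a)] If $D=\emptyset$, then $D_h=\emptyset$.
\item[(b)] If $\phi=2\psi$, then $y_h\in W^{1,\infty}(\Omega,\R^3)$ and $\|y_h\|_{L^\infty}\le\|r\|_{L^\infty}+c_0h$, with $c_0$ depending only on $\psi$.
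\end{itemize}
\end{itemize}
\end{theorem}

This is complemented by Theorem~\ref{theo:compactness}. A sequence of bounded energy is precompact in $\mathcal X$ if it is bounded in measure. In general it becomes precompact once the fragments of the plate are suitably translated. Both theorems rest on the following estimate.

\begin{theorem}\label{theo:rigidity}
Let $n\ge2$, $1<p<\infty$, and let $U\subset\R^n$ be a bounded Lipschitz domain. There is $C=C(U,p)$ such that for every $y\in GSBV^p(U,\R^n)$ there exist a set $E\subset\R^n$, a map $w\in W^{1,p}(U,\R^n)$ and a rigid motion $a$ with
\begin{gather*}
 w=y\ \text{ a.e.\ in }U\setminus E,\qquad\Ha^{n-1}(\partial^*E)+|E|^{\frac{n-1}{n}}\le C\Ha^{n-1}(J_y),\\
 (\diam U)^{-1}\|w-a\|_{L^p(U)}+\|\nabla w-\nabla a\|_{L^p(U)}\le C\|\dist(\nabla y,\SO(n))\|_{L^p(U)} .
\end{gather*}
The constant is invariant under translations and dilations of $U$.
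\end{theorem}

\begin{remark}
\begin{enumerate}
\item The functionals of \cite{SS} are the restrictions of $\E_h$ to $W^{1,2}(\Omega,\R^3)\times\F(\Omega)$. By (i) and (ii)(b) they $\Gamma$-converge to $\E$ with $\phi_0=2\psi_0$, without the minimal droplet assumption. Since the curvature term in \cite{FKZplates} is nonnegative, the lower bound and compactness also hold for that model, for any $\kappa_h\ge0$.
\item By (i) and (ii)(a), for every norm $\phi$ the Griffith energies $h^{-2}\int_\Omega W(\nabla_hy)\dd x+\int_{J_y}\phi(\nu_h)\dd\Ha^2$ $\Gamma$-converge in measure to $\frac1{24}\int_\omega Q_2(\II)\dd x'+\int_{J_r\cup J_{\nabla r}}\phi_0(\nu)\dd\Ha^1$.
\item The bounds on $E$ in Theorem~\ref{theo:rigidity} are optimal up to the constant, as one sees by cutting out a small ball and translating it. If $J_y$ is large, $E$ may cover $U$. We neither prove nor need a piecewise estimate for that case in the style of \cite{FS}. Nor do we claim that the voids in (ii) satisfy the minimal droplet assumption.
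\end{enumerate}
\end{remark}

\section{Geometric rigidity}

In this section we prove Theorem~\ref{theo:rigidity}. We begin with a one-sided estimate for pairs of points.

\begin{lemma}\label{lem:pairs}
Let $V\subset\R^n$ be a ball of radius at most $1$, let $g\in BV(V,\R^n)$, and let $K$ be $\delta$-small. Suppose that $\mu$ is a finite measure on $V$ with $|Dg\,\xi|\le\Le^n+\mu$ on $V\setminus K$ for all unit vectors $\xi$. Then, for all $\lambda>0$,
\[
 \Le^{2n}\big(\{(z,\tilde z)\in V\times V:|g(z)-g(\tilde z)|>|z-\tilde z|+\lambda\}\big)\le C(n)\big(\delta+\lambda^{-1}\mu(V)\big).
\]
\end{lemma}

\begin{proof}
Fix $\xi$ with $0<|\xi|<2$. The points $z\in V$ for which $z+\R\xi$ meets $K$ form a set of measure at most $C\delta$. Let $X$ be the set of all other $z\in V\cap(V-\xi)$ with $|g(z+\xi)-g(z)|>|\xi|+\lambda$. Since $X+t\xi\subset V\setminus K$ for $0\le t\le1$, we have
\[
 (|\xi|+\lambda)|X|\le\int_X|g(z+\xi)-g(z)|\dd z\le\int_0^1|Dg\,\xi|(X+t\xi)\dd t\le|\xi||X|+2\mu(V).
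\]
Hence $|X|\le2\mu(V)/\lambda$, and we integrate over $\xi$.
\end{proof}

The main step is a rigidity estimate in measure.

\begin{proposition}\label{prop:weak}
For each $\theta\in(0,1)$ there are $\eta_1,C_1>0$, depending only on $n$ and $\theta$, with the following property. If $B$ is a ball of radius $\rho$, $y\in GSBV^p(B,\R^n)$, $\Ha^{n-1}(J_y)\le\eta_1\rho^{n-1}$ and $\eps>\fint_Bd_y\dd x$, then there is a rigid motion $a$ with
\[
 |\{x\in B:|y(x)-a(x)|>C_1\rho\eps\}|\le\theta|B| .
\]
\end{proposition}

\begin{proof}
By scaling we may assume $B=B_1(0)$. We use a parameter $\delta>0$ which is small in terms of $n$ and $\theta$, and we then take $\eta_1$ small in terms of $\delta$. Constants $C$ depend only on $n$. If $\eps\ge\eta_1$, we apply Lemma~\ref{lem:poincare} with $s=\eps/\eta_1^2$ to the components of $y-\id$. Since $\int_B|\nabla y-\Id|\dd x\le C(1+\eps)$, the claim follows with a translation $a$. So let $\eps<\eta_1$.
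\medskip

\noindent{\bf Lipschitz approximation.}
Let $\eta_0=\eta_0(n)$ be the constant of Lemma~\ref{lem:pointwise} for a ball. By \eqref{eq:vitali} there is a $C\eta_1$-small set $K\supset Z(J_y,\eta_0)$. Let $G$ be the set of points of approximate continuity of $y$ in $B\setminus K$ at which $\M d_y\le1$. On $G$ we have $\M|\nabla y|\le\sqrt n+1$. By Lemma~\ref{lem:pointwise}, $y|_G$ therefore extends to a $C$-Lipschitz map $w:\R^n\to\R^n$. Then $d_w\le C$, and $d_w=d_y$ a.e.\ on $G$. As $|\{\M d_y>1\}|\le C\eps$, we get
\begin{align}\label{eq:dw}
 \int_{B\setminus K}d_w\dd x\le C\eps,\qquad|B\setminus G|+\int_Bd_w^2\dd x\le C\eta_1 .
\end{align}
By \eqref{eq:FJM}, after composing $y$ and $w$ with a rigid motion, $\|w-\id\|_{W^{1,2}(B)}^2\le C\eta_1$. In view of the Lipschitz bound, for small $\eta_1$ we thus have
\begin{align}\label{eq:close}
 \|w-\id\|_{L^\infty(B)}<\delta,\qquad\|\det\nabla w-1\|_{L^1(B)}\le\delta,\qquad|B\setminus G|\le\delta .
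\end{align}
We may also assume that $K$ and some set $\tilde K\supset w(K)$ are $\delta$-small.
\medskip

\noindent{\bf A generalized inverse.}
Let $V=B_{1-\delta}(0)$. By \eqref{eq:close}, $V$ does not meet $w(\partial B)$, and $\deg(w,B,z)=1$ for $z\in V$. For a.e.\ $z\in V$ the sum
\[
 g(z)=\sum_{x\in B\cap w^{-1}(z)}\sgn(\det\nabla w(x))\,x
\]
is finite. By the area formula and the degree formula for Lipschitz maps, $g\in L^1(V,\R^n)$ and
\begin{align}\label{eq:area}
 \int_Vf\dd z=\int_Bf(w)\det\nabla w\dd x,\qquad\int_Vfg\dd z=\int_Bf(w)\,x\det\nabla w\dd x
\end{align}
for all bounded Borel functions $f$ vanishing outside $V$.

Let $f\in C_c^1(V)$ and $|\xi|=1$, and write $\adj X=(\cof X)^T$. The function $f\circ w$ has compact support in $B$, and
\[
 (\partial_\xi f)(w)\det\nabla w=\nabla(f\circ w)\cdot(\adj\nabla w)\xi .
\]
The field $(\adj\nabla w)\xi$ is divergence free by Piola's identity. Integration by parts gives
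\[
 \int_Vg\,\partial_\xi f\dd z=-\int_Bf(w)\,(\adj\nabla w)\xi\dd x .
\]
Hence $g\in BV(V,\R^n)$, and $Dg\,\xi$ is the restriction to $V$ of the push-forward $w_\#(\chi_B(\adj\nabla w)\xi\,\Le^n)$.

The function $X\mapsto|(\adj X)\xi|-\det X$ is locally Lipschitz and vanishes on $\SO(n)$. Therefore $|(\adj\nabla w)\xi|\le\det\nabla w+Cd_w$. If $Y\subset V\setminus\tilde K$ is a Borel set, then $w^{-1}(Y)$ does not meet $K$, and the first identity in \eqref{eq:area} yields
\[
 |Dg\,\xi|(Y)\le\int_{B\cap w^{-1}(Y)}(\det\nabla w+Cd_w)\dd x=|Y|+\mu(Y),\qquad\mu=C\,w_\#(\chi_{B\setminus K}\,d_w\,\Le^n).
\]
By \eqref{eq:dw}, $\mu(V)\le C\eps$. Lemma~\ref{lem:pairs} thus applies to $g$ on $V$. It also applies to $w$ on $B$, with the measure $\chi_{B\setminus K}d_w\Le^n$, because $|\nabla w\,\xi|\le1+d_w$. For
\[
 \lambda=\eps/\delta
\]
the exceptional set of pairs has measure at most $C\delta$ in both cases.
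\medskip

\noindent{\bf Most distances are almost preserved.}
Let $N(z)=\#(B\cap w^{-1}(z))$. Then $N\ge1$ on $V$, and $\int N\dd z=\int_B|\det\nabla w|\dd x\le|B|+\delta$. It follows that
\[
 \int_{V\cap\{N\ge2\}}N\dd z\le2\int_V(N-1)\dd z\le C\delta .
\]
By the area formula and \eqref{eq:close}, the set
\[
 X=\{x\in B:w(x)\in V,\ \det\nabla w(x)\ge\tfrac12,\ N(w(x))=1\}
\]
satisfies $|B\setminus X|\le C\delta$. On $X$ we have $g\circ w=\id$, and $w_\#(\chi_X\Le^n)\le2\Le^n$. The estimate for $g$ therefore shows that $|x-\tilde x|\le|w(x)-w(\tilde x)|+\lambda$ outside a set of pairs of measure $C\delta$. Together with the estimate for $w$ we obtain
\begin{align}\label{eq:pairs}
 \Le^{2n}(\mathcal P)\le C\delta,\qquad\mathcal P=\big\{(x,\tilde x)\in B\times B:\big||w(x)-w(\tilde x)|-|x-\tilde x|\big|>\lambda\big\}.
\end{align}
\medskip

\noindent{\bf The rigid motion.}
Fix a small $c=c(n)>0$. Choose $x_0\in B_c(0)$ and $x_i\in B_c(e_i/2)$, $1\le i\le n$, such that no pair $(x_i,x_j)$ lies in $\mathcal P$ and each set $\mathcal P_i=\{x:(x,x_i)\in\mathcal P\}$ has measure at most $\sqrt\delta$. This is possible because, by \eqref{eq:pairs} and Chebyshev's inequality, the tuples violating one of these conditions have measure at most $C\sqrt\delta$.

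Let $P$ and $\tilde P$ be the matrices with columns $x_i-x_0$ and $w(x_i)-w(x_0)$. Both are close to $\frac12\Id$. Polarization gives $|\tilde P^T\tilde P-P^TP|\le C\lambda$. So $F=\tilde PP^{-1}$ satisfies $\det F>0$ and $|F^TF-\Id|\le C\lambda$, and hence $|F-R|\le C\lambda$ for some $R\in\SO(n)$. For $x\in B\setminus\bigcup_{i=0}^n\mathcal P_i$, polarization also gives
\[
 |\tilde P^T(w(x)-w(x_0))-P^T(x-x_0)|\le C\lambda .
\]
Multiplying by $RP^{-T}$ we find $|w(x)-w(x_0)-R(x-x_0)|\le C\lambda$. Since $y=w$ on $G$, the claim follows with $C_1=C/\delta$, provided $\delta+(n+1)\sqrt\delta\le\theta|B|$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:rigidity}]
The last assertion follows by scaling, so we fix $U$. A Lipschitz domain satisfies the interior corkscrew and Harnack chain conditions (see \cite{JK}). We use them in the following form. There is $N=N(U)$, and for $x\in U$ and $0<\rho\le\diam U$ there is a ball $B^{x,\rho}\subset U\cap B_\rho(x)$, such that:
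\begin{quote}
If $|x-\tilde x|\le3\rho$ and $\rho/2\le\tilde\rho\le2\rho$, then $B^{x,\rho}$ and $B^{\tilde x,\tilde\rho}$ are the ends of a chain of at most $N$ balls in $U\cap B_{N\rho}(x)$ with radii at least $\rho/N$. Of two consecutive balls one contains the other, and their radii differ by a factor of at most $2$.
\end{quote}
Let $\eta_1$ be given by Proposition~\ref{prop:weak} for $\theta=2^{-n-2}$, and put $\eta=\eta_1(N(N+10))^{1-n}$. Let $E\supset Z(J_y,\eta)$ be the set provided by \eqref{eq:vitali}. It satisfies the asserted bounds. Set $F=U\setminus E$. If $|F|=0$, we take $w=a=\id$. Assume now $|F|>0$.
\medskip

\noindent{\bf Covering.}
For $0<\sigma<\diam U$ let $\rho(x)=\frac1{10}(\sigma+\dist(x,F))$. Choose a maximal family of points $x_i\in U$ such that the balls $B_{\rho_i/10}(x_i)$ are disjoint, where $\rho_i=\rho(x_i)$. This family is finite. As $\rho$ is $\frac1{10}$-Lipschitz, the balls $B_{\rho_i/2}(x_i)$ cover $U$. If two of the balls $B_i=B_{\rho_i}(x_i)$ intersect, the ratio of their radii is at most $\frac{11}{9}$. So the $B_i$ have bounded overlap, and there is a smooth partition of unity $(\zeta_i)$ on $U$ with $\zeta_i=0$ outside $B_i$ and $|\nabla\zeta_i|\le C/\rho_i$.

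Each $x_i$ is at distance less than $10\rho_i$ from a point of $F$. Hence
\[
 \Ha^{n-1}(J_y\cap B_{N\rho_i}(x_i))\le\eta\big((N+10)\rho_i\big)^{n-1}=\eta_1(\rho_i/N)^{n-1}.
\]
Proposition~\ref{prop:weak} thus applies on every ball $B\subset U\cap B_{N\rho_i}(x_i)$ of radius at least $\rho_i/N$, with $\eps=\sigma+\fint_Bd_y\dd x$. We fix a corresponding rigid motion $a_B$, and we write $a_i$ for the one belonging to $B^{x_i,\rho_i}$. Note that $\eps\le C(\sigma+\M d_y(x))$ for all $x\in B_i$.
\medskip

\noindent{\bf Interpolation.}
Let $x\in U\cap B_i\cap B_j$, and join $B^{x_i,\rho_i}$ to $B^{x_j,\rho_j}$ by a chain. For two consecutive balls, the two exceptional sets of Proposition~\ref{prop:weak} cover at most half of the smaller one. Applying \eqref{eq:affine} on the remaining part and summing along the chain, we get
\[
 \rho_i^{-1}|a_j(x)-a_i(x)|+|\nabla a_j-\nabla a_i|\le C(\sigma+\M d_y(x)).
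\]
For the smooth map $w_\sigma=\sum_j\zeta_ja_j$ we have $w_\sigma-a_i=\sum_j\zeta_j(a_j-a_i)$, and therefore
\[
 d_{w_\sigma}\le|\nabla w_\sigma-\nabla a_i|\le C(\sigma+\M d_y)\qquad\text{on }U\cap B_i .
\]
By the maximal theorem and \eqref{eq:FJM} there are rigid motions $a^\sigma$ with
\begin{align}\label{eq:wsigma}
 \|w_\sigma-a^\sigma\|_{W^{1,p}(U)}\le C\big(\sigma+\|d_y\|_{L^p(U)}\big).
\end{align}
\medskip

\noindent{\bf Convergence.}
Let $x\in F$ be a point of approximate continuity of $y$ with $\M d_y(x)<\infty$. If $x\in B_i$, then $\rho_i\le\sigma/9$. Moreover, $|y-a_i|\le C\rho_i(\sigma+\M d_y(x))$ on a subset of $B_{2\rho_i}(x)$ of measure at least $c\rho_i^n$. As $\sigma\to0$, this subset contains a point $z$ with $|y(z)-y(x)|=o(1)$. Since $|a_i(z)-a_i(x)|\le2\rho_i$, we obtain $|a_i(x)-y(x)|=o(1)$, uniformly in such $i$. So $w_\sigma\to y$ a.e.\ on $F$. As $|F|>0$, \eqref{eq:wsigma} shows that the $a^\sigma$ are bounded. Along a subsequence, $a^\sigma\to a$ and $w_\sigma\rightharpoonup w$ in $W^{1,p}$. These limits have the required properties.
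\end{proof}

\section{Compactness}\label{sec:compactness}

\begin{theorem}\label{theo:compactness}
Let $h\to0$ along a sequence, and let $\sup_h\E_h(y_h,D_h)<\infty$.
\begin{itemize}
\item[(i)] If $(\chi_{\Omega\setminus D_h}y_h)$ is bounded in measure, then there is $(r,D)\in\Iso\times\F(\omega)$ such that, for a subsequence,
\[
 (y_h,D_h)\to(r,D)\ \text{ in }\mathcal X,\qquad\chi_{\Omega\setminus D_h}\nabla_hy_h\to\chi_{\omega\setminus D}(\nabla r,\partial_1r\wedge\partial_2r)\ \text{ in }L^2 .
\]
\item[(ii)] In general there are, for a subsequence, maps $c_h\in SBV^2(\Omega,\R^3)$ with finitely many values such that $\E_h(y_h-c_h,D_h)\le\E_h(y_h,D_h)+o(1)$ and (i) applies to $(y_h-c_h,D_h)$.
\end{itemize}
\end{theorem}

\begin{proof}
We redefine $y_h(x)=(x',hx_3)$ on $D_h$. Let $(v_h,A_h)$ be the corresponding pair on $\Omega_h$, so that $v_h=\id$ on $A_h$. Set $S_h=(J_{v_h}\cap A_h^0)\cup(\Omega_h\cap\partial^*A_h)$. Then $J_{v_h}\subset S_h$, and the energy bound gives
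\begin{align}\label{eq:apriori}
 \int_{\Omega_h}d_{v_h}^2\dd x\le Ch^3,\qquad\Ha^2(S_h)\le Ch .
\end{align}

\noindent{\bf Good and bad boxes.}
For $q\in h\Z^2$ let $T_q=(q+(-h,h)^2)\times(0,h)$. We call $q$ \emph{good} if $T_q\subset\Omega_h$ and $\Ha^2(S_h\cap T_q)\le\eta h^2$, where $\eta$ is a small absolute constant. For good $q$, Theorem~\ref{theo:rigidity} provides $w_q\in W^{1,2}(T_q,\R^3)$ and a rigid motion $a_q$ such that, with $E_q=\{x\in T_q:w_q\ne v_h\}$,
\begin{align}\label{eq:box}
 \int_{T_q}h^{-2}|w_q-a_q|^2+|\nabla w_q-\nabla a_q|^2\dd x\le Ce_q,\qquad|E_q|\le C\sqrt\eta\,h\,\Ha^2(S_h\cap T_q)\le\frac{h^3}{4}.
\end{align}
Here $e_q=\int_{T_q}d_{v_h}^2\dd x$. By \eqref{eq:apriori}, $\sum_qe_q\le Ch^3$ and $\sum_q|E_q|\le Ch^2$.

Let $\omega_h\subset\omega$ be the interior of the union of all closed squares of the grid $h\Z^2$ whose four vertices are good. By \eqref{eq:apriori} and the regularity of $\partial\omega$, at most $C/h$ other squares meet $\omega$. Thus
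\begin{align}\label{eq:omegah}
 |\omega\setminus\omega_h|\le Ch,\qquad\Ha^1(\partial\omega_h)\le C .
\end{align}
If $q,\tilde q$ are good vertices of the same square, then $w_q=w_{\tilde q}$ on a set of measure at least $h^3/2$. So \eqref{eq:affine} and \eqref{eq:box} give
\begin{align}\label{eq:neighbors}
 h^{-2}\sup_{T_q}|a_q-a_{\tilde q}|^2+|\nabla a_q-\nabla a_{\tilde q}|^2\le Ch^{-3}(e_q+e_{\tilde q}).
\end{align}

\noindent{\bf Interpolation.}
Let $\zeta_q(x')$ be the piecewise bilinear nodal functions of the grid. Summing over good $q$, we define
\[
 \tilde y_h(x)=\sum_q\zeta_q(x')\,w_q(x',hx_3),\qquad\tilde R_h=\chi_{\omega_h}\sum_q\zeta_q\nabla a_q .
\]
Then $\tilde y_h\in W^{1,2}(\Omega,\R^3)$, and $\tilde R_h$ is bounded with $J_{\tilde R_h}\subset\partial\omega_h$. Let $R_h:\omega\to\SO(3)$ be equal to $\nabla a_q$ on each square of $\omega_h$ with lower left vertex $q$, and to $\Id$ elsewhere. Over such a square we write
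\[
 \sum_{\tilde q}\zeta_{\tilde q}w_{\tilde q}-a_q=\sum_{\tilde q}\zeta_{\tilde q}(w_{\tilde q}-a_{\tilde q})+\sum_{\tilde q}\zeta_{\tilde q}(a_{\tilde q}-a_q),\qquad\tilde R_h-R_h=\sum_{\tilde q}\zeta_{\tilde q}(\nabla a_{\tilde q}-\nabla a_q).
\]
Using $|\nabla\zeta_{\tilde q}|\le C/h$, \eqref{eq:box}, \eqref{eq:omegah} and \eqref{eq:neighbors}, and summing over the squares, we obtain
\begin{gather}
 \|\nabla_h\tilde y_h-R_h\|_{L^2(\omega_h\times(0,1))}\le Ch,\qquad|\{x\in\Omega:\tilde y_h\ne y_h\}|\le Ch,\label{eq:replacement}\\
 \|\tilde R_h-R_h\|_{L^2(\omega_h)}\le Ch,\qquad\|\nabla\tilde R_h\|_{L^2(\omega)}\le C.\label{eq:rotations}
\end{gather}

\noindent{\bf Convergence.}
By Ambrosio's theorem, \eqref{eq:omegah} and \eqref{eq:rotations}, for a subsequence $\tilde R_h$ and $R_h$ converge in $L^2$ to some $R\in SBV^2(\omega,\R^{3\times3})$ with values in $\SO(3)$. By \eqref{eq:replacement}, $\nabla_hy_h\to R$ in measure. Since $\dist(\nabla_hy_h,\SO(3))\to0$ in $L^2$, this convergence holds in $L^2(\Omega)$.

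The energy bound gives $|D\chi_{D_h}|(\Omega)\le C$ and $|D_3\chi_{D_h}|(\Omega)\le Ch$. Hence, for a subsequence, $\chi_{D_h}\to\chi_D$ with $D\in\F(\omega)$. Also $\Ha^2(J_{y_h})\le C$. Under the hypothesis of (i), Ambrosio's theorem yields $y_h\to r$ a.e.\ for a subsequence, where $r\in GSBV^2(\Omega,\R^3)$ and $\nabla r=(R',0)$. If $u_h$ is a component of $y_h$ truncated at $\pm T$, then
\[
 |D_3u_h|(\Omega)\le\int_\Omega|\partial_3y_h|\dd x+2T\int_{J_{y_h}}|\nu_3|\dd\Ha^2\le C(1+T)h .
\]
So $r$ does not depend on $x_3$. Thus $r\in\Iso$ and $R=(\nabla'r,\partial_1r\wedge\partial_2r)$, which proves (i).
\medskip

\noindent{\bf Translation of the fragments.}
For (ii) we argue in the spirit of \cite{Fr19}. By \eqref{eq:coarea} we can select, for each component of $y_h$ and each $k\in\Z$, a level in $(k,k+1)$ such that the boundaries of all these superlevel sets have total area at most $C$ outside $J_{y_h}$. The levels divide $\R^3$ into boxes of diameter less than $4$. Let $P_h^1,P_h^2,\dots$ be their preimages, ordered by decreasing volume, and let $p_h^j$ be a point of the $j$-th box. Since $\Ha^2$-a.e.\ point lies in at most two of the sets $\partial^*P_h^j$, their areas have a bounded sum. By the isoperimetric inequality, $\sum_j|P_h^j|^{2/3}\le C$, and so $|P_h^j|\le Cj^{-3/2}$.

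Pass to a subsequence such that each $|p_h^j-p_h^k|$ is bounded or tends to infinity. Call $j$ \emph{leading} if the latter holds for all $k<j$. Choose $N_h\to\infty$ so slowly that the points of $\Pi_h=\{p_h^j:j\le N_h\text{ leading}\}$ have mutual distances greater than $4N_h$. As $\int_{\Omega_h}|\nabla v_h|\dd x\le Ch$, \eqref{eq:coarea} gives $t_h\in(N_h,2N_h)$ with
\[
 \sum_{p\in\Pi_h}\Ha^2\big(\Omega_h\cap\partial^*\{|v_h-p|<t_h\}\setminus J_{v_h}\big)\le Ch/N_h .
\]
Let $c_h=p$ on $\{|y_h-p|<t_h\}$ for $p\in\Pi_h$, and $c_h=0$ elsewhere. Subtracting $c_h$ increases the energy by at most $C/N_h$. For each fixed $j$, the map $y_h-c_h$ stays bounded on $P_h^j$ as $h\to0$. Since $\sum_{j>k}|P_h^j|\le Ck^{-1/2}$, the sequence $(y_h-c_h)$ is bounded in measure.
\end{proof}

\section{The lower bound}

We now prove Theorem~\ref{theo:main}(i). We first show that a thin rod can break or fold only if almost all of its fibers are cut. For a map $u$ defined on a box $I\times\Sigma\subset\R\times\R^2$, we denote the set of intact fibers by
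\[
 L(u)=\{z\in\Sigma:(I\times\{z\})\cap J_u=\emptyset\}.
\]

\begin{lemma}\label{lem:gap}
Let $P=(0,\ell)\times(0,1)^2$ with $\ell\ge1$ and $2\ell\in\mathbb N$. Let $P^0$ and $P^1$ be the unit cubes at its two ends. Suppose $u_k\in GSBV^2(P,\R^3)$ satisfy
\[
 \|d_{u_k}\|_{L^2(P)}\to0,\qquad\sup_k\Ha^2(J_{u_k})<\infty,\qquad|L(u_k)|\ge\delta>0 .
\]
Suppose also that there are rigid motions $b_k$ and sets $E_k^0,E_k^1$ of measure at most $\delta/4$ with
\[
 \|u_k-\id\|_{L^2(P^0\setminus E_k^0)}+\|u_k-b_k\|_{L^2(P^1\setminus E_k^1)}\to0 .
\]
Then $b_k\to\id$.
\end{lemma}

\begin{proof}
It suffices to prove this for a subsequence. By \eqref{eq:coarea} there are $t_k\in(1,2)$ such that the sets $\{|u_k-\id|>t_k\}$ have bounded perimeters. Let $\hat u_k=\id+e_1$ on these sets and $\hat u_k=u_k$ elsewhere. By Ambrosio's theorem we may assume $\hat u_k\to u\in SBV^2(P,\R^3)$ boundedly a.e. Then
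\[
 f_k:=\min\{1,|u_k-\id|\}=\min\{1,|\hat u_k-\id|\}\to f:=\min\{1,|u-\id|\}\qquad\text{a.e.}
\]

We claim that $\nabla u\in\SO(3)$ a.e. Divide $P$ into cubes $Q$ of side $s=\frac1{2m}$, $m\in\mathbb N$, and apply Theorem~\ref{theo:rigidity} to $\hat u_k$ on each of them. The exceptional sets $E_{k,Q}\subset Q$ satisfy
\[
 \sum_Q|E_{k,Q}|\le s\sum_Q|E_{k,Q}|^{2/3}\le Cs\,\Ha^2(J_{\hat u_k})\le Cs .
\]
For a subsequence, $|E_{k,Q}|\to\eps_Q$ for each $Q$. If $\eps_Q<|Q|$, the associated rigid motions are bounded, and we may assume that they converge to some $a_Q$. Then $\|u-a_Q\|_{L^2(Q\setminus E_{k,Q})}\to0$, so $|Q\cap\{u\ne a_Q\}|\le\eps_Q$. It follows that $|\{\nabla u\notin\SO(3)\}|\le Cs$, and the claim is proved by letting $s\to0$.

By piecewise rigidity, $u$ coincides with distinct rigid motions on the sets of a Caccioppoli partition. The fixed points of a rigid motion other than $\id$ lie on a line. Hence $X=\{f=0\}$ is negligible or one of the sets of the partition. By \cite[Theorem~4.17]{AFP}, $\Ha^2$-a.e.\ point of $P\cap\partial^*X$ lies on the interface with another set of the partition. The trace of $f$ from that side is positive outside a line. Therefore
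\begin{align}\label{eq:XJ}
 P\cap\partial^*X\subset J_f .
\end{align}

We may assume that $d_{u_k}(\cdot,z)\to0$ in $L^2(0,\ell)$ for a.e.\ $z\in(0,1)^2$. The set $L$ of those $z$ that belong to infinitely many $L(u_k)$ has measure at least $\delta$. Since $|\partial_1f_k|\le2+d_{u_k}$, for a.e.\ $z\in L$ a subsequence of $f_k(\cdot,z)$ is bounded in $W^{1,2}(0,\ell)$. So $f(\cdot,z)$ has no jumps. By slicing and \eqref{eq:XJ}, $\chi_X(\cdot,z)$ is constant for a.e.\ $z\in L$.

The hypothesis on $P^0$ gives $|P^0\setminus X|\le\delta/4$. Hence this constant is $1$ for a set of $z$ of measure at least $3\delta/4$, and $|P^1\cap X|\ge3\delta/4$. As $u_k\to\id$ a.e.\ on $X$, the hypothesis on $P^1$ shows that $|b_k-\id|\le o(1)$ on subsets of $P^1$ of measure at least $\delta/4$. We conclude by \eqref{eq:affine}.
\end{proof}

\begin{lemma}\label{lem:rod}
For each $M>0$ there is $C_M$ with the following property. Let $0<\ell\le1$ and
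\[
 T_h=(0,\ell+2h)\times(0,h)^2,\qquad T_h^0=(0,2h)\times(0,h)^2,\qquad T_h^1=\ell e_1+T_h^0 .
\]
For a sequence $h\to0$ let $v_h\in GSBV^2(T_h,\R^3)$ satisfy $\int_{T_h}d_{v_h}^2\dd x\le Mh^4$ and $\Ha^2(J_{v_h})\le Mh^2$. Assume that, for some $Y^0,Y^1\in\R^3\times\R^{3\times3}$,
\begin{align}\label{eq:ends}
 h^{-2}\Ha^2(J_{v_h}\cap T_h^i)+\fint_{T_h^i}\min\{1,|(v_h,\nabla v_h)-Y^i|\}\dd x\to0,\qquad i=0,1 .
\end{align}
If $|Y^1-Y^0|>C_M\sqrt\ell$, then $h^{-2}|L(v_h)|\to0$.
\end{lemma}

\begin{proof}
Suppose $|L(v_h)|\ge\delta h^2$ along a subsequence, where $0<\delta\le1$. We show that $|Y^1-Y^0|\le C_M\sqrt\ell$ with $C_M$ independent of $\delta$.

Let $q_j=\frac{jh}{2}e_1$ and $Q_j=q_j+(0,h)^3$ for $0\le j\le m=\lceil2\ell/h\rceil$. Then $Q_0\subset T_h^0$ and $Q_m\subset T_h^1$. Call $j$ good if $\Ha^2(J_{v_h}\cap Q_j)\le\eta h^2$. For small $\eta=\eta(\delta)$ and good $j$, Theorem~\ref{theo:rigidity} gives a rigid motion $a_j$ and a set $E_j$ with
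\begin{align}\label{eq:rodcube}
 |E_j|\le\frac{\delta h^3}{8},\qquad\int_{Q_j\setminus E_j}h^{-2}|v_h-a_j|^2+|\nabla v_h-\nabla a_j|^2\dd x\le C\eps_j,\qquad\eps_j=\int_{Q_j}d_{v_h}^2\dd x .
\end{align}
The constant $C$ is absolute, and $\sum_j\eps_j\le2Mh^4$. Put $Y_j=(a_j(q_j),\nabla a_j)$. By \eqref{eq:ends} and \eqref{eq:rodcube}, the indices $0$ and $m$ are good for small $h$, and $Y_0\to Y^0$, $Y_m\to Y^1$.

If $j$ and $j+1$ are good, then $|Q_j\cap Q_{j+1}\setminus(E_j\cup E_{j+1})|\ge h^3/4$. So \eqref{eq:affine} gives
\[
 |Y_{j+1}-Y_j|\le h+Ch^{-3/2}(\eps_j+\eps_{j+1})^{1/2}.
\]
By the Cauchy--Schwarz inequality, for $h<\ell$ the sum of all these terms is at most
\[
 mh+C(Mmh)^{1/2}\le C_M\sqrt\ell .
\]

There are at most $2M/\eta$ indices that are not good. It therefore remains to show that $|Y_k-Y_j|\to0$ whenever $j<k$ are good indices, depending on $h$, with no good index in between. As $k-j$ is bounded, we may assume that it is constant. On $P=(0,1+\frac{k-j}{2})\times(0,1)^2$ consider
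\[
 u_h(x)=h^{-1}\big(a_j^{-1}(v_h(q_j+hx))-q_j\big),\qquad b_h(x)=h^{-1}\big(a_j^{-1}(a_k(q_j+hx))-q_j\big).
\]
We have $\|d_{u_h}\|_{L^2}^2\le Mh$, $\Ha^2(J_{u_h})\le M$ and $|L(u_h)|\ge\delta$. By \eqref{eq:rodcube}, the last hypothesis of Lemma~\ref{lem:gap} holds with errors of order $\sqrt h$. Hence $b_h\to\id$, which implies $|Y_k-Y_j|\to0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:main}(i)]
We may assume that $\E_h(y_h,D_h)$ has a finite limit, and we pass to subsequences freely. By Theorem~\ref{theo:compactness}, $(r,D)\in\Iso\times\F(\omega)$. We keep the normalization and notation from its proof. In particular,
\[
 Y_h:=(y_h,\nabla_hy_h,\chi_{D_h})\to Y:=(r,R,\chi_D)\qquad\text{in measure on }\Omega .
\]
We write $J=J_{(r,R)}\cap D^0$ and treat the two parts of the energy separately.
\medskip

\noindent{\bf Lower bound for the surface part.}
For $\xi\in\R^2$ and Borel sets $U\subset\omega$ let
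\[
 \sigma_h^\xi(U)=\frac1h\int_{J_{v_h}\cap A_h^0\cap(U\times(0,h))}|\xi\cdot\nu'|\dd\Ha^2+\frac1{2h}\int_{\partial^*A_h\cap(U\times(0,h))}|\xi\cdot\nu'|\dd\Ha^2 .
\]
We claim that, for open $U\subset\subset\omega$,
\begin{align}\label{eq:directional}
 \liminf_{h\to0}\sigma_h^\xi(U)\ge\int_{J\cap U}|\xi\cdot\nu|\dd\Ha^1 .
\end{align}
The argument uses only \eqref{eq:apriori} and the convergence of $Y_h$. After a rotation of the coordinates $x'$ we may therefore assume $\xi=e_1$. We may also assume that the lower limit is a limit.

Let $T_h(x')=(x',0)+(0,2h)\times(0,h)^2$ and
\[
 \alpha_h(x')=h^{-2}\Ha^2(S_h\cap T_h(x'))+\int_{(0,2)\times(0,1)^2}\min\{1,|Y_h(x'+hz',z_3)-Y(x')|\}\dd z .
\]
By Fubini's theorem, the integral of the first term over $U$ is at most $2\Ha^2(S_h)\le Ch$. The integral of the second term tends to $0$, by the convergence of $Y_h$ and the continuity of translations in measure. So, for a subsequence, $\alpha_h(x')\to0$ for a.e.\ $x'\in U$. We call such points \emph{regular}.

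For $s\in\R$ let $\Omega_{h,s}=\{x\in\Omega_h:s<x_2<s+h\}$ and
\[
 n_h(s)=h^{-1}\sigma_h^{e_1}(U\cap\{s<x_2<s+h\}),\qquad m_h(s)=h^{-4}\int_{\Omega_{h,s}}d_{v_h}^2\dd x+h^{-2}\Ha^2(S_h\cap\Omega_{h,s}).
\]
Then $\int n_h\dd s=\sigma_h^{e_1}(U)$, and $\int m_h\dd s\le C$ by \eqref{eq:apriori}. We will show that, for a.e.\ $s$ and all $\kappa>0$,
\begin{align}\label{eq:count}
 \liminf_{h\to0}\big(n_h(s)+\kappa m_h(s)\big)\ge\#\{t:(t,s)\in J\cap U\}.
\end{align}
Fatou's lemma and the limit $\kappa\to0$ then give \eqref{eq:directional}.

For a.e.\ $s$, almost all points of $U\cap\{x_2=s\}$ are regular, and the set on the right of \eqref{eq:count} is finite. At each of its elements the slice $(r,R)(\cdot,s)$ jumps, and $\chi_D(\cdot,s)=0$ nearby. Fix such an $s$ and a subsequence that realizes the lower limit. We may assume that $m_h(s)\le M$ along it. Around the jump points we can then choose disjoint intervals $[t_0,t_1]$ of length at most $1$, with $[t_0,t_1]\times\{s\}\subset U$, such that $(t_0,s)$ and $(t_1,s)$ are regular points outside $D$ and
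\[
 |(r,R)(t_1,s)-(r,R)(t_0,s)|>C_M\sqrt{t_1-t_0}.
\]

Consider the rod $(t_0,t_1+2h)\times(s,s+h)\times(0,h)$. By Lemma~\ref{lem:rod}, all but a fraction $o(1)$ of its fibers meet $J_{v_h}\subset S_h$. By regularity of the end points, all but a fraction $o(1)$ of its fibers miss $S_h$ and lie outside $A_h$ within $T_h(t_0,s)$ and $T_h(t_1,s)$. Almost every fiber with the latter property crosses $\partial^*A_h$ an even number of times. So all but a fraction $o(1)$ of the fibers meet $J_{v_h}\cap A_h^0$ at least once or $\partial^*A_h$ at least twice. Each rod thus contributes at least $1-o(1)$ to $n_h(s)$. This proves \eqref{eq:count}.

Now let $\mu_h(U)$ be the surface part of $\E_h(y_h,D_h)$ located in $U\times(0,1)$. We may assume that the measures $\mu_h$ converge weakly$^*$ on $\omega$ to some $\mu$. Suppose $|\xi\cdot\nu'|\le\phi_0(\nu')$ for all $\nu'\in\R^2$. Then $\mu_h\ge\sigma_h^\xi$, because $\phi\le2\psi$. By \eqref{eq:directional}, $\mu(\overline U)\ge\int_{J\cap U}|\xi\cdot\nu|\dd\Ha^1$. Letting $U$ shrink to an arbitrary compact set, we see that $\mu\ge|\xi\cdot\nu|\,\Ha^1$ on $J$. The supremum over a countable dense set of such $\xi$ gives $\mu\ge\phi_0(\nu)\Ha^1$ on $J$.

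If $|\xi\cdot\nu'|\le\psi_0(\nu')$ for all $\nu'$, then $\mu_h(U)\ge|D_\xi\chi_{D_h}|(U\times(0,1))$. By lower semicontinuity of the variation, the same reasoning gives $\mu\ge\psi_0(\nu)\Ha^1$ on $\omega\cap\partial^*D$. Since $J$ and $\partial^*D$ are disjoint,
\[
 \liminf_{h\to0}\mu_h(\omega)\ge\mu(\omega)\ge\int_J\phi_0(\nu)\dd\Ha^1+\int_{\omega\cap\partial^*D}\psi_0(\nu)\dd\Ha^1 .
\]

\noindent{\bf Lower bound for the bulk part.}
By \eqref{eq:replacement} we may assume that
\[
 G_h:=\chi_{\omega_h}h^{-1}(R_h^T\nabla_h\tilde y_h-\Id)\rightharpoonup G\qquad\text{in }L^2(\Omega,\R^{3\times3}).
\]
Let $X_h$ be the set of points in $(\omega_h\times(0,1))\setminus D_h$ at which $\tilde y_h=y_h$ and $|G_h|\le h^{-1/2}$. Then $\chi_{X_h}\to\chi_{\omega\setminus D}$ in measure, so $\chi_{X_h}G_h\rightharpoonup\chi_{\omega\setminus D}G$. Almost everywhere on $X_h$ we have $W(\nabla_hy_h)=W(\Id+hG_h)$. Taylor expansion and the convexity of $Q_3$ give
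\begin{align}\label{eq:taylor}
 \liminf_{h\to0}h^{-2}\int_{\Omega\setminus D_h}W(\nabla_hy_h)\dd x\ge\liminf_{h\to0}\frac12\int_\Omega Q_3(\chi_{X_h}G_h)\dd x\ge\frac12\int_{(\omega\setminus D)\times(0,1)}Q_2(G'')\dd x .
\end{align}

To identify the first moment of $G''$ we consider
\[
 f_h=\chi_{\omega_h}\frac{12}{h}\int_0^1(x_3-\tfrac12)\,\tilde y_h\dd x_3=\chi_{\omega_h}\int_0^16x_3(1-x_3)\,h^{-1}\partial_3\tilde y_h\dd x_3 .
\]
These maps lie in $GSBV^2(\omega,\R^3)$ and have $J_{f_h}\subset\partial\omega_h$. By \eqref{eq:replacement}, $f_h\to Re_3$ in $L^2$. Since $R_h$ does not depend on $x_3$,
\[
 \nabla f_h=12R_h\int_0^1(x_3-\tfrac12)G_h'\dd x_3\rightharpoonup12R\int_0^1(x_3-\tfrac12)G'\dd x_3\qquad\text{in }L^2 .
\]
By \eqref{eq:omegah} and Ambrosio's theorem, the limit equals $\nabla(Re_3)$. Multiplying by $(\nabla r)^T$ we obtain $12\int_0^1(x_3-\frac12)G''\dd x_3=\II$. Thus $G''-(x_3-\frac12)\II$ is orthogonal to $x_3-\frac12$ in $L^2(0,1)$, and
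\[
 \int_0^1Q_2(G'')\dd x_3\ge\frac1{12}Q_2(\II)\qquad\text{a.e.\ in }\omega .
\]
Together with \eqref{eq:taylor} this completes the proof.
\end{proof}

\section{The upper bound}

It remains to prove Theorem~\ref{theo:main}(ii). By part (i), only the upper estimate for the energy is needed. We may assume that $r$ is bounded. Indeed, by \eqref{eq:coarea} there are $T_k\to\infty$ with $\Ha^1(\omega\cap\partial^*\{|r|>T_k\}\setminus J_r)\to0$. Replacing $r$ by $(x',0)$ on $\{|r|>T_k\}$ gives bounded maps $r_k\in\Iso$ with $r_k\to r$ in measure and $\limsup_k\E(r_k,D)\le\E(r,D)$.

Fix $\eps>0$. We construct pairs with $\limsup_h\E_h(y_h,D_h)\le\E(r,D)+C\eps$ which have the additional properties in (ii) and whose limit differs from $(r,D)$ on a set of measure at most $2\eps$. Here $C$ depends only on $\phi$ and $\psi$. A diagonal argument then finishes the proof.
\medskip

\noindent{\bf Truncation.}
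Let $\Gamma$ and $E$ be given by Lemma~\ref{lem:lusin} for $J=J_{(r,R)}$. As $\nabla r$ is bounded, the lemma provides $\hat r\in W^{1,\infty}(\omega\setminus\Gamma,\R^3)$ with $\hat r=r$ outside $E$. Since $\M|\nabla R|\in L^2$, the quantity $\kappa(\lambda)=\int_{\{\M|\nabla R|>\lambda\}}(\M|\nabla R|)^2\dd x'$ decreases to $0$ as $\lambda\to\infty$. We set
\[
 \lambda_h=h^{-1}\max\{h^{1/2},\kappa(h^{-1/2})^{1/4}\},\qquad O_h=\{\M|\nabla R|>\lambda_h\}.
\]
Then $h\lambda_h\to0$, $\lambda_h^2|O_h|\to0$ and $h^{-2}|O_h|\to0$. Lemma~\ref{lem:lusin} with $\lambda=\lambda_h$ gives uniformly bounded maps $R_h\in W^{1,\infty}(\omega\setminus\Gamma,\R^{3\times3})$ with $|\nabla R_h|\le C\lambda_h$ and $R_h=R$ outside $E\cup O_h$. It follows that
\begin{align}\label{eq:Rh}
 h\|\nabla R_h\|_{L^\infty}+h^{-1}\|R_h-R\|_{L^2(\omega\setminus E)}+\|\nabla R_h-\nabla R\|_{L^2(\omega\setminus E)}\to0 .
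\end{align}
The function $f_h=\chi_{\omega\setminus E}|R_h-R|$ vanishes outside $O_h$, so $\int_\omega|\nabla f_h|\dd x'=o(h)$. Its jump set lies in $\Gamma\cup J\cup\partial^*E$. By \eqref{eq:coarea} there is $t_h\in(0,h)$ such that $E_h=E\cup\{f_h>t_h\}$ satisfies
\begin{align}\label{eq:Eh}
 |R_h-R|\le h\ \text{ on }\omega\setminus E_h,\qquad|E_h\setminus E|\to0,\qquad\limsup_{h\to0}\Ha^1(\omega\cap\partial^*E_h\setminus\Gamma)\le\eps .
\end{align}

\noindent{\bf Tilting the interfaces.}
As in \cite{SS}, we shear the reference configuration to give the interfaces their optimal slope. Write $t=x_3-\frac12$. For $\beta\in C_c^\infty(\omega,\R^2)$ let
\[
 \Theta_h(x)=(x'+ht\beta(x'),x_3),\qquad K_h=\begin{pmatrix}\Id+ht\nabla\beta&\beta\\0&1\end{pmatrix}.
\]
For small $h$, $\Theta_h$ is a diffeomorphism of $\overline\Omega$, and $\Theta_h\to\id$ in $C^1$. With $H=\operatorname{diag}(1,1,h)$ we have $\nabla\Theta_h=H^{-1}K_hH$. For $\Sigma\subset\omega$ we write $\Theta_h[\Sigma]=\Theta_h(\Sigma\times(0,1))$. If $\Sigma$ is rectifiable, the area formula gives
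\begin{align}\label{eq:tilt}
 \int_{\Theta_h[\Sigma]}\psi(\nu_h)\dd\Ha^2=\int_{\Sigma\times(0,1)}\psi\big((\cof K_h)(\nu,0)\big)\dd\Ha^2=\int_\Sigma\psi(\nu,-\beta\cdot\nu)\dd\Ha^1+O(h)\,\Ha^1(\Sigma),
\end{align}
and likewise for $\phi$.

Let $\Sigma_1,\Sigma_2\subset\omega$ be disjoint rectifiable sets of finite length. Choose a measurable $c$ with $\phi(\nu,c)=\phi_0(\nu)$ on $\Sigma_1$ and $\psi(\nu,c)=\psi_0(\nu)$ on $\Sigma_2$. Then $|c|\le c_1$, with $c_1$ depending only on the norms. Approximating $-c\nu$ in $L^1(\Sigma_1\cup\Sigma_2,\Ha^1)$, we find $\beta$ with $|\beta|\le c_1$ and
\begin{align}\label{eq:beta}
 \int_{\Sigma_1}\phi(\nu,-\beta\cdot\nu)\dd\Ha^1+\int_{\Sigma_2}\psi(\nu,-\beta\cdot\nu)\dd\Ha^1\le\int_{\Sigma_1}\phi_0(\nu)\dd\Ha^1+\int_{\Sigma_2}\psi_0(\nu)\dd\Ha^1+\eps .
\end{align}
The sets $\Sigma_1,\Sigma_2$ are specified below and do not depend on $h$.
\medskip

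\noindent{\bf The elastic energy.}
Let $\bar\beta=(\beta,1)\in\R^3$ and $g\in C_c^\infty(\omega,\R^3)$. We define
\[
 u_h=\hat r+ht\,R_h\bar\beta+\tfrac12h^2t^2g\in W^{1,\infty}((\omega\setminus\Gamma)\times(0,1),\R^3),\qquad w_h=u_h\circ\Theta_h^{-1}.
\]
Then $(\nabla_hw_h)\circ\Theta_h=(\nabla_hu_h)K_h^{-1}$. On $(\omega\setminus E_h)\times(0,1)$ we compute
\[
 \nabla_hu_h-RK_h=\Big(ht\big(\nabla(R_h\bar\beta)-\nabla r\nabla\beta\big)+\tfrac12h^2t^2\nabla g,\ \ (R_h-R)\bar\beta+htg\Big).
\]
On this set we write $R^T(\nabla_hw_h)\circ\Theta_h=\Id+hG_h$, and we put $G_h=0$ elsewhere. By \eqref{eq:Rh} and \eqref{eq:Eh},
\begin{align}\label{eq:Gh}
 h\|G_h\|_{L^\infty}\to0,\qquad G_h\to t\chi_{\omega\setminus E}G\ \text{ in }L^2,\qquad G=R^T\big((\partial_1R)\bar\beta,(\partial_2R)\bar\beta,g\big)\begin{pmatrix}\Id&-\beta\\0&1\end{pmatrix}.
\end{align}

Since $\operatorname{curl}\nabla r$ is a singular measure, $\partial_1\partial_2r=\partial_2\partial_1r$ a.e. So $\partial_jr\cdot\partial_i\partial_kr$ is symmetric in $(i,k)$. By the isometry constraint it is antisymmetric in $(j,k)$, and hence it vanishes. This shows that $G''=\II$. The third column of $G$ is $R^Tg$ plus a fixed $L^2$ function. By density we can therefore choose $g$ such that $\int_\omega(Q_3(G)-Q_2(\II))\dd x'\le\eps$.

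By \eqref{eq:Gh}, $\dist(\nabla_hw_h,\SO(3))\to0$ uniformly on $\Theta_h[\omega\setminus E_h]$. Frame indifference and Taylor expansion now give
\begin{align}\label{eq:elastic}
 \limsup_{h\to0}h^{-2}\int_{\Theta_h[\omega\setminus(D\cup E_h)]}W(\nabla_hw_h)\dd x\le\frac1{24}\int_{\omega\setminus D}Q_2(\II)\dd x'+\eps .
\end{align}

\noindent{\bf Recovery sequences with cracks.}
Take $\Sigma_1=\Gamma\cap D^0$ and $\Sigma_2=\omega\cap\partial^*D$. Set
\[
 D_h=\Theta_h[D],\qquad y_h=w_h\ \text{ on }\Theta_h[\omega\setminus E_h],\qquad y_h(x)=(x',hx_3)\ \text{ on }\Theta_h[E_h].
\]
The elastic energy vanishes on $\Theta_h[E_h]$. Moreover, $\Omega\cap\partial^*D_h=\Theta_h[\Sigma_2]$ and
\[
 J_{y_h}\cap D_h^0\subset\Theta_h\big[\Sigma_1\cup(\omega\cap\partial^*E_h\setminus\Gamma)\big].
\]
By \eqref{eq:Eh}, \eqref{eq:tilt}, \eqref{eq:beta}, \eqref{eq:elastic} and $\Ha^1(\Gamma\setminus J)\le\eps$, we get $\limsup_h\E_h(y_h,D_h)\le\E(r,D)+C\eps$. Also $\chi_{D_h}\to\chi_D$, and $y_h\to r$ in measure outside $E\times(0,1)$. This proves the general statement and (a).
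\medskip

\noindent{\bf Recovery sequences without cracks.}
Let $\phi=2\psi$. In suitable coordinates each arc of $\Gamma$ is a graph $\{(\tau,\gamma(\tau)):\tau_0\le\tau\le\tau_1\}$ with $\gamma\in C^1(\R)$. For small $s>0$ let $\Gamma_s$ be the union of the corresponding strips
\[
 \{(\tau,\gamma(\tau)+\sigma):\tau_0-s<\tau<\tau_1+s,\ |\sigma|<s\},
\]
and put $\hat D=D\cup\Gamma_s$. Then $\partial^*\hat D\subset(\partial^*D\setminus\Gamma)\cup(\partial\Gamma_s\setminus D^1)$. By slicing, for a.e.\ $\tau$ the point $(\tau,\gamma(\tau)\pm s)$ lies in $D^1$ for all small $s$ if the trace of $\chi_D$ on the corresponding side of $\Gamma$ equals $1$. By dominated convergence,
\[
 \limsup_{s\to0}\int_{\partial\Gamma_s\setminus D^1}\psi_0(\nu)\dd\Ha^1\le2\int_{\Gamma\cap D^0}\psi_0(\nu)\dd\Ha^1+\int_{\Gamma\cap\partial^*D}\psi_0(\nu)\dd\Ha^1 .
\]
We can therefore fix $s$ such that $|\Gamma_s|\le\eps$ and
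\begin{align}\label{eq:Dhat}
 \int_{\omega\cap\partial^*\hat D}\psi_0(\nu)\dd\Ha^1\le2\int_{J\cap D^0}\psi_0(\nu)\dd\Ha^1+\int_{\omega\cap\partial^*D}\psi_0(\nu)\dd\Ha^1+C\eps .
\end{align}

Take $\Sigma_1=\emptyset$ and $\Sigma_2=\omega\cap\partial^*\hat D$. Let $\zeta(x')$ be a smooth function that vanishes near $\Gamma$ and equals $1$ outside $\Gamma_s$. We set
\[
 D_h=\Theta_h[\hat D\cup E_h],\qquad y_h=(\zeta u_h)\circ\Theta_h^{-1}\in W^{1,\infty}(\Omega,\R^3).
\]
Then $y_h=w_h$ outside $D_h$. Since $\Gamma$ lies in the interior of $\hat D$, we have $\partial^*(\hat D\cup E_h)\subset\partial^*\hat D\cup(\partial^*E_h\setminus\Gamma)$. The energy estimate follows from \eqref{eq:Eh}, \eqref{eq:tilt}, \eqref{eq:beta}, \eqref{eq:elastic} and \eqref{eq:Dhat}. The limit of $(y_h,D_h)$ agrees with $(r,D)$ outside $E\cup\Gamma_s$.

Finally, for small $h$ we have $|y_h|\le\|r\|_{L^\infty}+(1+c_1)h$ outside $D_h$. Composing $y_h$ with the projection onto the closed ball of this radius changes it only inside $D_h$. This proves (b). \hfill$\Box$

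\appendix

\section{Auxiliary results}

\subsection*{Poincar\'e inequalities}

The first lemma is a weak form of the Poincar\'e inequality of De Giorgi, Carriero and Leaci \cite{DCL}.

\begin{lemma}\label{lem:poincare}
Let $V\subset\R^n$ be a ball or a cube, $u\in GSBV^p(V)$, and let $m$ be a median of $u$. Then, for all $s>0$,
\[
 |\{x\in V:|u-m|>s\}|^{\frac{n-1}{n}}\le C(n)\Big(\Ha^{n-1}(J_u)+\frac1s\int_V|\nabla u|\dd x\Big).
\]
\end{lemma}

\begin{proof}
By \eqref{eq:coarea} there is $t\in(m,m+s)$ such that the perimeter of $\{u>t\}$ in $V$ is at most the expression in brackets. Since $|\{u>t\}|\le|V|/2$, the relative isoperimetric inequality bounds $|\{u>m+s\}|$. The set $\{u<m-s\}$ is treated in the same way.
\end{proof}

Next we adapt the well-known pointwise estimate for Sobolev functions (see \cite{Haj}) to functions with jumps.

\begin{lemma}\label{lem:pointwise}
Let $V\subset\R^n$ be the image of an open cube under an $L$-bi-Lipschitz map. There are $\eta_0,C>0$, depending only on $n$ and $L$, such that the following holds. If $u\in GSBV^p(V)$ and $J_u\subset J$, then
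\[
 |u(x)-u(\tilde x)|\le C|x-\tilde x|\big(\M|\nabla u|(x)+\M|\nabla u|(\tilde x)\big)
\]
for all points $x,\tilde x\in V\setminus Z(J,\eta_0)$ of approximate continuity of $u$.
\end{lemma}

\begin{proof}
A bi-Lipschitz change of variables affects only the constants, so let $V$ be a cube. Choose a cube $Q_0\subset V$ of side $\ell\le2|x-\tilde x|$ whose closure contains $x$ and $\tilde x$. Let $Q_0\supset Q_1\supset\dots$ be successive dyadic subcubes with $x\in\overline{Q_k}$, and let $m_k$ be a median of $u$ on $Q_k$. We have $\Ha^{n-1}(J_u\cap Q_k)\le C\eta_0(2^{-k}\ell)^{n-1}$. If $\eta_0$ is small, Lemma~\ref{lem:poincare} shows that
\[
 |u-m_k|\le C2^{-k}\ell\,\M|\nabla u|(x)
\]
on $Q_k$ outside a set of measure $2^{-n-2}|Q_k|$. So the estimates for $k$ and $k+1$ hold at a common point, and $|m_k-m_{k+1}|\le C2^{-k}\ell\,\M|\nabla u|(x)$. Since $m_k\to u(x)$, we get $|u(x)-m_0|\le C\ell\,\M|\nabla u|(x)$. The same holds for $\tilde x$.
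\end{proof}

\subsection*{Lipschitz truncation on cracked domains}

By an \emph{arc} we mean a rotated graph of a $C^1$ function over a compact interval. A related approximation by Sobolev functions is contained in \cite{CCS}.

\begin{lemma}\label{lem:lusin}
Let $J\subset\omega$ be rectifiable with $\Ha^1(J)<\infty$, and let $\eps>0$. There are a finite union $\Gamma\subset\omega$ of disjoint arcs and a set $E\in\F(\omega)$ with
\[
 \Ha^1(J\triangle\Gamma)+\Ha^1(\omega\cap\partial^*E)+|E|\le\eps
\]
and the following property. For each bounded $u\in SBV^2(\omega,\R^m)$ with $J_u\subset J$ and each $\lambda\ge1$ there is $u_\lambda\in W^{1,\infty}(\omega\setminus\Gamma,\R^m)$ with
\[
 |u_\lambda|\le C,\qquad|\nabla u_\lambda|\le C\lambda,\qquad u_\lambda=u\ \text{ a.e.\ on }\{\M|\nabla u|\le\lambda\}\setminus E,
\]
where $C$ does not depend on $\lambda$.
\end{lemma}

\begin{proof}
Let $\delta>0$. By rectifiability there is $\Gamma$ with $\Ha^1(J\triangle\Gamma)\le\delta$. Every point of $\overline\omega$ other than the end points of the arcs has an open neighborhood $V$ such that $V\cap\omega\setminus\Gamma$ has one or two components, each an $L$-bi-Lipschitz image of a square. As $C^1$ arcs are almost flat at small scales, $L$ depends only on $\omega$. Let $\eta_0$ be the corresponding constant of Lemma~\ref{lem:pointwise}.

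Let $K_0$ be a $\delta$-small set containing the end points. By \eqref{eq:vitali} there is a $5\delta/\eta_0$-small set $K_1\supset Z(J\setminus\Gamma,\eta_0)$. For small $\delta$, the set $E=\omega\cap(K_0\cup K_1)$ satisfies the asserted bound. Cover the compact set $\overline\omega\setminus K_0$ by finitely many of the neighborhoods, say $V_i$. Choose $\zeta_i\in C_c^\infty(V_i)$ whose sum is $1$ on this compact set.

Consider a component of $V_i\cap\omega\setminus\Gamma$. By Lemma~\ref{lem:pointwise}, $u$ is $C\lambda$-Lipschitz on its intersection with $\{\M|\nabla u|\le\lambda\}\setminus E$, up to a null set. We extend it from there to the whole component, keeping the Lipschitz bound and the $L^\infty$ bound up to a constant factor. This defines $u_{\lambda,i}$ on $V_i\cap\omega\setminus\Gamma$, and $u_\lambda=\sum_i\zeta_iu_{\lambda,i}$ has the required properties.
\end{proof}

\begin{thebibliography}{99}

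\bibitem{AT}
S.~Almi and E.~Tasso. Brittle fracture in linearly elastic plates. {\em Proc. Roy. Soc. Edinburgh Sect. A}, 153:68--103, 2023.

\bibitem{AFP}
L.~Ambrosio, N.~Fusco, and D.~Pallara. {\em Functions of bounded variation and free discontinuity problems}. Oxford University Press, New York, 2000.

\bibitem{BZ}
A.~Blake and A.~Zisserman. {\em Visual reconstruction}. MIT Press, Cambridge, MA, 1987.

\bibitem{BCS}
A.~Braides, A.~Chambolle, and M.~Solci. A relaxation result for energies defined on pairs set-function and applications. {\em ESAIM Control Optim. Calc. Var.}, 13:717--734, 2007.

\bibitem{BF}
A.~Braides and I.~Fonseca. Brittle thin films. {\em Appl. Math. Optim.}, 44:299--323, 2001.

\bibitem{CCS}
F.~Cagnetti, A.~Chambolle, and L.~Scardia. Korn and Poincar\'e-Korn inequalities for functions with a small jump set. {\em Math. Ann.}, 383:1179--1216, 2022.

\bibitem{CCF}
A.~Chambolle, S.~Conti, and G.~Francfort. Korn-Poincar\'e inequalities for functions with a small jump set. {\em Indiana Univ. Math. J.}, 65:1373--1399, 2016.

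\bibitem{CGP}
A.~Chambolle, A.~Giacomini, and M.~Ponsiglione. Piecewise rigidity. {\em J. Funct. Anal.}, 244:134--153, 2007.

\bibitem{CFI}
S.~Conti, M.~Focardi, and F.~Iurlano. Integral representation for functionals defined on $SBD^p$ in dimension two. {\em Arch. Ration. Mech. Anal.}, 223:1337--1374, 2017.

\bibitem{CS}
S.~Conti and B.~Schweizer. Rigidity and Gamma convergence for solid-solid phase transitions with $SO(2)$ invariance. {\em Comm. Pure Appl. Math.}, 59:830--868, 2006.

\bibitem{DFT}
G.~Dal~Maso, G.~A. Francfort, and R.~Toader. Quasistatic crack growth in nonlinear elasticity. {\em Arch. Ration. Mech. Anal.}, 176:165--225, 2005.

\bibitem{DCL}
E.~De~Giorgi, M.~Carriero, and A.~Leaci. Existence theorem for a minimum problem with free discontinuity set. {\em Arch. Ration. Mech. Anal.}, 108:195--218, 1989.

\bibitem{FM}
G.~A. Francfort and J.-J. Marigo. Revisiting brittle fracture as an energy minimization problem. {\em J. Mech. Phys. Solids}, 46:1319--1342, 1998.

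\bibitem{Fr19}
M.~Friedrich. A compactness result in $GSBV^p$ and applications to $\Gamma$-convergence for free discontinuity problems. {\em Calc. Var. Partial Differential Equations}, 58:Paper No.~86, 2019.

\bibitem{Fr20}
M.~Friedrich. Griffith energies as small strain limit of nonlinear models for nonsimple brittle materials. arXiv:1906.07817, 2019.

\bibitem{FKZrig}
M.~Friedrich, L.~Kreutz, and K.~Zemas. Geometric rigidity in variable domains and derivation of linearized models for elastic materials with free surfaces. arXiv:2107.10808, 2021.

\bibitem{FKZrods}
M.~Friedrich, L.~Kreutz, and K.~Zemas. Derivation of effective theories for thin 3D nonlinearly elastic rods with voids. {\em Math. Models Methods Appl. Sci.}, 34:723--777, 2024.

\bibitem{FKZplates}
M.~Friedrich, L.~Kreutz, and K.~Zemas. Derivation of Kirchhoff-type plate theories for elastic materials with voids. arXiv:2504.05837, 2025.

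\bibitem{FS}
M.~Friedrich and B.~Schmidt. A quantitative geometric rigidity result in SBD. arXiv:1503.06821, 2015.

\bibitem{FJM}
G.~Friesecke, R.~D. James, and S.~M\"uller. A theorem on geometric rigidity and the derivation of nonlinear plate theory from three-dimensional elasticity. {\em Comm. Pure Appl. Math.}, 55:1461--1506, 2002.

\bibitem{Haj}
P.~Haj{\l}asz. Sobolev spaces on an arbitrary metric space. {\em Potential Anal.}, 5:403--415, 1996.

\bibitem{Har}
D.~Harutyunyan. Korn and Poincar\'e-Korn inequalities for thin domains in $GSBD^p$. arXiv:2609.21261, 2026.

\bibitem{JK}
D.~S. Jerison and C.~E. Kenig. Boundary behavior of harmonic functions in non-tangentially accessible domains. {\em Adv. Math.}, 46:80--147, 1982.

\bibitem{JL}
R.~L. Jerrard and A.~Lorent. On multiwell Liouville theorems in higher dimension. {\em Adv. Calc. Var.}, 6:247--298, 2013.

\bibitem{John}
F.~John. Rotation and strain. {\em Comm. Pure Appl. Math.}, 14:391--413, 1961.

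\bibitem{SS21}
M.~Santilli and B.~Schmidt. Two phase models for elastic membranes with soft inclusions. arXiv:2106.01120, 2021.

\bibitem{SS}
M.~Santilli and B.~Schmidt. A Blake-Zisserman-Kirchhoff theory for plates with soft inclusions. {\em J. Math. Pures Appl.}, 2023. doi:10.1016/j.matpur.2023.05.005, arXiv:2205.04512.

\bibitem{Sch}
B.~Schmidt. A Griffith-Euler-Bernoulli theory for thin brittle beams derived from nonlinear models in variational fracture mechanics. {\em Math. Models Methods Appl. Sci.}, 27:1685--1726, 2017.

\end{thebibliography}

\end{document}
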